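\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{application}[theorem]{Application}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Car}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Sym}{{\rm Sym}}

\title{The $p$-ranks of curves on generic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $p$-ranks of the curves on a generic hypersurface $X \subset \PP^n$ of degree $d$ in characteristic $p>0$. When $d$ is large in terms of $n \geq 3$, the first theorem shows that the smallest $p$-rank is $\binom{d-1}{2}-3(n-2)$ and that only plane sections attain it. This solves the $p$-rank form of Harris's problem on the least genus of a curve on $X$. The second theorem shows that a curve of degree $e$ on $X$ has $p$-rank at least a constant times $\min(de,d^3)$, and that its $p$-rank is asymptotic to $de/2$ when $e=o(d^2)$. No constant depends on $p$. The proofs use the Cartier operator to bound the dimension of a family of curves by their $p$-rank, together with a degeneration to projections of symmetric powers of an ordinary curve.
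\end{abstract}

\maketitle

\section{Introduction}

Suppose $X \subset \PP^n$ is a hypersurface of degree $d$ over an algebraically closed field $k$, with $n \geq 3$. Call $X$ {\it generic} if it has an equation whose coefficients are algebraically independent over the prime field. When $k$ is uncountable, a very general hypersurface is generic. A smooth plane section of $X$ has genus
\[g_d=\binom{d-1}{2},\]
and the planes in $\PP^n$ depend on $3(n-2)$ parameters.

When $k={\mathbb C}$, the curves on a generic $X$ are known to have large genus. Clemens proved that a curve of degree $e$ and geometric genus $g$ on $X$ satisfies $2g-2 \geq (d-2n+1)e$ \cite{Cl}. For $n=3$ and $d \geq 5$, Xu proved Harris's conjecture that the least geometric genus is $g_d-3$, the genus of a tritangent plane section \cite{Xu}. In characteristic $p>0$, smooth hypersurfaces of large degree can be unirational \cite{SK}, but Riedl and Woolf showed that a generic $X$ contains no rational curve if $d \geq 2n-1$ \cite{RW}.

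In this paper, we study Harris's problem with the $p$-rank in place of the genus. The {\it $p$-rank} of an integral curve $C$ in characteristic $p$, with smooth projective model $\tilde C$, is
\[f_C=\dim_{\FF_p} H^1_{\text{\'et}}(\tilde C,\FF_p).\]
It lies between $0$ and the genus of $\tilde C$, and $\tilde C$ is {\it ordinary} when it equals the genus. There are curves of $p$-rank $0$ in every genus, so lower bounds for the genus give no information about $f_C$. The main difficulty is to control the curves on $X$ of arbitrarily large degree and genus.

The first theorem determines the least $p$-rank and shows that it is followed by a short interval of values and then a long gap.

\begin{theorem} \label{Tintro1}
For $n \geq 3$, there is a constant $c_2=c_2(n)$ with the following property. Let $p$ be any prime and let $X \subset \PP^n$ be a generic hypersurface of degree $d \geq 2c_2$ in characteristic $p$.
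\begin{enumerate}
\item (See Theorem \ref{Tleast}) Every curve $C \subset X$ has $f_C \geq g_d-3(n-2)$. If $C$ is not a plane section, then $f_C \geq d^2-c_2d>g_d$.
\item (See Proposition \ref{Pplane}) For each $0 \leq \nu \leq 3(n-2)$, the plane sections of $X$ with $p$-rank $g_d-\nu$ form a non-empty family of dimension $3(n-2)-\nu$.
\end{enumerate}
\end{theorem}

The second theorem compares the $p$-rank with the degree. It shows that, for $e=o(d^2)$, the leading term $de/2$ of Clemens's bound for the genus is already accounted for by the $p$-rank.

\begin{theorem} \label{Tintro2}
For $n \geq 3$, there is a constant $c_1=c_1(n)>0$ with the following property. Let $p$ be any prime and let $C$ be a curve of degree $e$ on a generic hypersurface $X \subset \PP^n$ of degree $d$ in characteristic $p$.
\begin{enumerate}
\item (See Theorem \ref{Tlower}) If $d \geq 1/c_1$, then $f_C \geq c_1\min(de,d^3)$.
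\item (See Theorem \ref{Tasymp}) If $d \geq 20n$ and $e \leq d^2/(50n^2)$, then $|f_C-de/2| \leq 35n^3e^2/d$.
\end{enumerate}
\end{theorem}

The constants are explicit, but $1/c_1$ and $c_2$ are very large. Since the $p$-rank of a curve is at least that of any curve it dominates, Theorem \ref{Tintro1} has the following consequence.

\begin{application}
Let $X$ be as in Theorem \ref{Tintro1}. If $Y$ is a curve of any genus with $f_Y<g_d-3(n-2)$, then every morphism $Y \to X$ is constant. This applies to all supersingular curves and, by the Deuring--Shafarevich formula, to all Galois covers of $\PP^1$ of $p$-power degree with one branch point.
\end{application}

The paper is arranged as follows. Section \ref{Sback} fixes notation. In Section \ref{Sfamily}, we show that the dimension of a family of curves in a torus or an ordinary abelian variety is bounded in terms of their $p$-rank.

Section \ref{Sdegen} contains the main step. We view $X$ as one member of a large family of hypersurfaces inside a fixed $n$-fold, so that a curve $C \subset X$ moves in a large family on that $n$-fold. We then degenerate the $n$-fold until Section \ref{Sfamily} applies. The limit of $C$ may be a high multiple of a curve of low degree. This does no harm, because the dimension of a family of cycles cannot drop in the limit, while the $p$-rank cannot rise. The outcome is a lower bound for $f_C$ in terms of the Hilbert function of $C$.

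Section \ref{Sdegree} estimates that Hilbert function and proves Theorem \ref{Tintro2}. Section \ref{Sleast} proves Theorem \ref{Tintro1}. Section \ref{Sopen} compares the results and methods with earlier work and poses two questions.

\section{The $p$-rank and fields of definition} \label{Sback}

Let $\FF=\bar \FF_p$. All fields contain $\FF$, and $k$ is algebraically closed. A {\it curve} over $k$ is an integral variety of dimension one. Let $S_i$ be the space of forms of degree $i$ on a given projective space. For a closed subscheme $Z$, let $I_Z(i) \subset S_i$ be the subspace of forms vanishing on $Z$, and let $h_Z(i)=\dim S_i/I_Z(i)$.

Throughout, $X=\{F=0\} \subset \PP^n_k$ is generic of degree $d$, with the coefficients of $F$ algebraically independent over $\FF$. Enlarging $k$ preserves this condition and does not change $p$-ranks.

\subsection{The $p$-rank}

\begin{lemma} \label{Lprank}
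\begin{enumerate}
\item If $C' \to C$ is a dominant map of curves, then $f_C \leq f_{C'}$, with equality if the map is purely inseparable.
\item Suppose a semistable curve over a discrete valuation ring has smooth geometric generic fiber $Y$. If $Y_1, \ldots, Y_j$ are the components of its geometric special fiber, then $\sum_i f_{Y_i} \leq f_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In part (1), the Jacobian of $\tilde C$ is an isogeny factor of that of $\tilde C'$, and the two are isogenous in the purely inseparable case. In part (2), the Jacobian of the special fiber is an extension of the product of the Jacobians of the $\tilde Y_i$ by a torus, and the $p$-rank of a semi-abelian scheme does not increase under specialization; see for example \cite{FvdG}.
\end{proof}

\subsection{The number of parameters of a curve}

\begin{definition}
Let $L \subset k$ be algebraically closed, let $Z$ be a variety over $L$, and let $C \subset Z_k$ be a closed curve. Define $\tau(C/L)$ to be the transcendence degree over $L$ of the smallest field of definition of $C$ containing $L$.
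\end{definition}

Thus $\tau(C/L)$ is the dimension of the smallest family over $L$ to which $C$ belongs. If $Z$ is projective, it is the transcendence degree of the Chow point of $C$. Let $L_F$ be the algebraic closure of the field generated over $\FF$ by the coefficients of $F$.

\begin{lemma} \label{Lcount}
If $C \subset X$ is a curve, then $\tau(C/\FF) \geq h_C(d)+\tau(C/L_F)$.
\end{lemma}

\begin{proof}
The pair $(F,C)$ has transcendence degree $\dim S_d+\tau(C/L_F)$ over $\FF$. Since $F \in I_C(d)$, this is at most $\tau(C/\FF)+\dim I_C(d)$.
\end{proof}

\subsection{The Cartier operator}

Let $K$ be separable algebraic over a finitely generated extension of $L$ of transcendence degree $s$. Write $\Omega^i_K=\Omega^i_{K/L}$, so that $\dim_K \Omega^1_K=s$. The Cartier operator $\Car$ maps the closed $i$-forms onto $\Omega^i_K$, and its kernel consists of the exact forms. It is compatible with wedge products, satisfies $\Car(a^p\omega)=a\Car(\omega)$, and fixes each $du/u$ \cite[Theorem 7.2]{Ka}. Call a form {\it logarithmic} if it is closed and fixed by $\Car$.

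\section{Families of curves of given $p$-rank} \label{Sfamily}

The invariant $1$-forms on a torus or an ordinary abelian variety over $L$ have a basis of logarithmic forms. In this section, we use this fact to bound $\tau(C/L)$.

\subsection{Curves in tori and ordinary abelian varieties}

\begin{proposition} \label{Pcartier}
Let $G$ be a torus or an ordinary abelian variety of dimension $\gamma \geq 2$ over an algebraically closed field $L \subset k$. Let $C \subset G_k$ be a closed curve. Let $b$ be the number of points of $\tilde C$ at which the map to $G$ is not defined, and let $h=f_C+\max(b-1,0)$. Then
\[\tau(C/L) \leq (\gamma-1)h.\]
\end{proposition}

\begin{proof}
Let $K_0$ be the smallest field of definition of $C$ over $L$ and let $K$ be its separable closure. We may suppose $s=\tau(C/L) \geq 1$. Let $R$ be the function field of $C$ over $K$; it is separable over $K$. Let $Y$ be the regular projective model of $R/K$, which need not be smooth. Let $D \subset Y$ be the reduced divisor on which the map to $G$ is not defined.

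Let $\alpha_1, \ldots, \alpha_\gamma \in \Omega^1_R$ be the pullbacks of a logarithmic basis of the invariant forms. Fix a non-zero $K$-derivation $\partial$ of $R$. Since $R$ is generated over $K$ by functions on $G$, we can order the basis so that $\alpha_1(\partial) \neq 0$. Put $\omega_j=\alpha_1 \wedge \alpha_j$ for $2 \leq j \leq \gamma$, and consider the $K$-linear maps
\[\psi_j: \Omega^{s-1}_K \to \Omega^{s+1}_R, \qquad \eta \mapsto \eta \wedge \omega_j.\]
Their source has dimension $s$. It suffices to show that they have no common kernel and that each has rank at most $h$.

\medskip

{\bf The common kernel:}
Write $\eta$ as the contraction of a generator of $\Omega^s_K$ with an $L$-derivation $v$ of $K$. Extend $v$ to a derivation $\tilde v$ of $R$. Then $\psi_j(\eta)=0$ if and only if $\omega_j(\tilde v,\partial)=0$. Subtracting a multiple of $\partial$ from $\tilde v$, we can arrange that $\alpha_1(\tilde v)=0$. If $\eta$ is in the common kernel, it follows that $\alpha_j(\tilde v)=0$ for all $j$.

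Let $U \subset G$ be an affine open set over $L$ which meets $C$. Then $\tilde v$ kills the image of $\OO(U)$ in $R$. Hence $1 \otimes v$ preserves the ideal $I$ of $C$ in $\OO(U) \otimes_L K$. Consider the reduced echelon basis of $I$ with respect to a well-ordered $L$-basis of $\OO(U)$. Applying $1 \otimes v$ to one of its members gives an element of $I$ whose pivot coordinates all vanish, and this element must be $0$. So $v$ kills the entries of the echelon basis. These generate $K_0$, and thus $v=0$.

\medskip

{\bf Duality:}
Let $V=H^1(Y,\OO_Y(-D))$, with its $p$-linear Frobenius operator $\Phi$. The curve $Y$ comes from the generic fiber of a projective morphism of smooth $L$-varieties, so its dualizing sheaf is $\Omega^{s+1}_{Y/L} \otimes (\Omega^s_K)^{-1}$. Duality gives a perfect pairing
\[\langle \ , \ \rangle: H^0(Y,\Omega^{s+1}_{Y/L}(D)) \times V \to \Omega^s_K.\]
On forms of top degree, $\Car$ is the trace map of the absolute Frobenius. Trace maps are compatible with composition \cite{Ha}, and Frobenius commutes with $Y \to {\rm Spec}(K)$. Hence
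\begin{equation} \label{Eadjoint}
\langle \Car\theta, \xi \rangle=\Car\langle \theta, \Phi\xi \rangle.
\end{equation}

By the Artin--Schreier sequence, the fixed space $V^\Phi$ is $H^1_c(Y-D,\FF_p)$. Since $Y$ is normal, $\tilde C \to Y_k$ is a universal homeomorphism. It follows that $\dim_{\FF_p}V^\Phi=h$. Since $K$ is separably closed, Lang's theorem shows that $\Phi^N(V)$ lies in the $K$-span of $V^\Phi$ for large $N$. Iterating \eqref{Eadjoint}, we conclude:
\begin{equation} \label{Evanish}
\text{if $\Car\theta=\theta$ and $\langle \theta, V^\Phi \rangle=0$, then $\theta=0$.}
\end{equation}

\medskip

{\bf The rank:}
Fix $j$. The form $\omega_j$ is regular outside $D$ and has at most simple poles along $D$. So, for $\xi \in V^\Phi$, we can define $\beta_\xi \in \Omega^1_K$ by requiring that
\[\eta \wedge \beta_\xi=\langle \eta \wedge \omega_j, \xi \rangle \quad \text{for all } \eta \in \Omega^{s-1}_K.\]
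Since $\omega_j$ is logarithmic, \eqref{Eadjoint} gives
\begin{equation} \label{Ebeta}
\Car(\eta \wedge \beta_\xi)=\Car(\eta) \wedge \beta_\xi \quad \text{for all closed } \eta.
\end{equation}
If $s \geq 2$, taking $\eta=d\zeta$ shows that $\Car(\zeta \wedge d\beta_\xi)=0$ for all $\zeta \in \Omega^{s-2}_K$. Since $\Car$ is non-zero on $\Omega^s_K$, the form $\beta_\xi$ is closed. If $s=1$, it is closed automatically. Now \eqref{Ebeta} and the surjectivity of $\Car$ show that $\Car\beta_\xi=\beta_\xi$.

The map $\xi \mapsto \beta_\xi$ is $\FF_p$-linear, so the $\beta_\xi$ span a $K$-space of dimension $a \leq h$. Choose a basis $\beta_1, \ldots, \beta_a$ from among them, and extend it to a basis $\beta_1, \ldots, \beta_s$ of $\Omega^1_K$ using forms $du/u$. For $i>a$, let $\eta_i$ be the wedge product of all these forms except $\beta_i$. Then $\eta_i \wedge \omega_j$ is logarithmic, and it is orthogonal to $V^\Phi$ because $\eta_i \wedge \beta_\xi=0$. By \eqref{Evanish}, $\psi_j(\eta_i)=0$. Thus $\psi_j$ has rank at most $a \leq h$.
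\end{proof}

\begin{remark}
The ordinary hypothesis cannot be dropped. The translates of an elliptic curve in a supersingular abelian surface have $p$-rank $0$ and move in a family of dimension $1$.
\end{remark}

\subsection{Curves in projective space}

\begin{corollary} \label{Cproj}
Let $C \subset \PP^n_k$ be a curve of degree $e$, with $n \geq 2$, and let $L \subset k$ be algebraically closed.
\begin{enumerate}
\item If $C$ lies in a plane, then $\tau(C/L) \leq f_C+3e-1+3(n-2)$.
\item In general, $\tau(C/L) \leq f_C+(n+1)e+n-3$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $n=2$, choose coordinates over $L$ for which $C$ is not a coordinate line. Then part (1) is Proposition \ref{Pcartier} for $G={\mathbb G}_m^2$, with $1 \leq b \leq 3e$. For larger $n$, apply this after adjoining to $L$ the coordinates of the plane.

For part (2), choose general coordinates over $L$. Then $(x_0:x_1:x_2)$ maps $C$ birationally onto a plane curve of degree $e$. This plane curve is defined over an algebraically closed field of transcendence degree at most $f_C+3e-1$ over $L$, and so are $\tilde C$ and $\OO_{\tilde C}(1)$. The other $n-2$ coordinates lie in $H^0(\tilde C,\OO(1))$, which has dimension at most $e+1$.
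\end{proof}

\section{Degeneration to projections of symmetric powers} \label{Sdegen}

The goal of this section is Theorem \ref{Tkey}, which bounds $f_C$ from below for every curve $C \subset X$, whatever its degree. Fix the integers
\[a=n^2+n+2, \quad \gamma=\binom{a-1}{2}, \quad \mu=(n+1)(2\gamma+1), \quad r=\mu^n, \quad t=(\mu+1)^{n-1}.\]
Note that $r$ and $t$ are relatively prime, that $t \leq r$, and that $r \geq 5n$.

\subsection{An auxiliary ordinary curve}

Let $B$ be an ordinary smooth plane curve of degree $a$ over $\FF$; it has genus $\gamma$. The existence of $B$ is known \cite{Kob}. It also follows from Corollary \ref{Cproj}(1), since the generic plane curve has $\tau=\gamma+3a-1$ and ordinarity is an open condition.

A subscheme of $\PP^2$ of length at most $a-2$ imposes independent conditions on forms of degree $a-3$. By Riemann--Roch, an effective divisor of degree at most $a-2=n(n+1)$ on $B$ is therefore the only effective divisor in its class.

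\begin{definition}
A variety $T$ over $\FF$ is a {\it $B$-projection} if, for some $N \leq n$, there is a finite surjective morphism $\Sym^N B \to T$ whose geometric fibers have at most $n+1$ points.
\end{definition}

\begin{lemma} \label{Lprojection}
If $T$ is a $B$-projection and $C \subset T_k$ is a curve, then $\tau(C/\FF) \leq \gamma f_C$.
\end{lemma}

\begin{proof}
Let $R=k(C)$ and let $y \in T(R)$ be the generic point of $C$. The distinct points of $(\Sym^N B)(\bar R)$ above $y$ are effective divisors on $B$. Their sum $E$ has degree at most $n(n+1)$. Using a base point in $B(\FF)$, the class of $E$ gives a point $u \in J(\bar R)$ of the Jacobian $J$ of $B$.

The point $u$ is fixed by ${\rm Aut}(\bar R/R)$, so $k(u)$ lies in a purely inseparable extension of $R$. On the other hand, $u$ determines $E$, so $y$ is algebraic over $\FF(u)$. Hence the closure of $u$ in $J_k$ is a curve $C'$, and $f_{C'} \leq f_C$ by Lemma \ref{Lprank}(1).

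Suppose $C'$ is defined over an algebraically closed field $L \subset k$. Then $L(u)$ has transcendence degree $1$ over $L$, so $L(y)$ has transcendence degree at most $1$. The closure of $y$ in $T_L$ is thus a curve whose base change is $C$. Therefore $\tau(C/\FF) \leq \tau(C'/\FF)$, and the latter is at most $\gamma f_{C'}$ by Proposition \ref{Pcartier}.
\end{proof}

\subsection{Hypersurfaces which are $B$-projections}

\begin{lemma} \label{Lbundle}
For $N \geq 1$ and $\mu' \geq \mu$, there is an ample line bundle $\LL$ on $\Sym^N B$ of degree $(\mu')^N$ such that the sections of each positive power of $\LL$ take arbitrary values at any $n+2$ distinct points.
\end{lemma}

\begin{proof}
For a line bundle $M$ on $B$, let $M^{(N)}$ be its norm along the universal divisor over $\Sym^N B$. This construction is multiplicative in $M$. The pullback of $M^{(N)}$ to $B^N$ is $M^{\boxtimes N}$, so $M^{(N)}$ has degree $(\deg M)^N$.

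Suppose $M$ is very ample. Send a divisor $z_1+\cdots+z_N$ to the polynomial $\phi \mapsto \prod_i \phi(z_i)$ on $H^0(B,M)$, taken up to a scalar. This morphism to a projective space is given by sections of $M^{(N)}$, and it is injective by unique factorization. So $M^{(N)}$ is ample, has no base points, and separates any two points.

Now take $\LL=M^{(N)}$, where $M$ has degree $\mu'$ and is a product of $n+1$ line bundles of degree at least $2\gamma+1$. Given $n+2$ distinct points, a product of sections of the factors can be chosen to vanish at any $n+1$ of them and not at the last. The same then holds for the powers of $\LL$.
\end{proof}

\begin{lemma} \label{Lequations}
\begin{enumerate}
\item There is a non-zero form $Q \in S_t$ over $\FF$ whose zero set $T_1 \subset \PP^n$ is a $B$-projection.
\item For each $m \geq 1$, there is a polynomial $A(x,w)=w^r+\sum_{i<r}A_i(x)w^i$ over $\FF$, with $A_i \in S_{(r-i)m}$, whose zero set $T_2$ in the total space of $\OO_{\PP^n}(m)$ is a $B$-projection.
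\end{enumerate}
\end{lemma}

\begin{proof}
For part (1), apply Lemma \ref{Lbundle} with $N=n-1$ and $\mu'=\mu+1$. General sections $x_0, \ldots, x_n$ of $\LL$ define a finite morphism to $\PP^n$, whose image cycle is a divisor of degree $t$. Let $Q$ be its equation. The $(n+1)$-tuples of distinct points form a variety of dimension $n^2-1$. Such a tuple lies in a fiber only if the square matrix of values of the $x_i$ has rank at most $1$, which is a condition of codimension $n^2$ on the sections. So no fiber has $n+1$ points.

For part (2), take $N=n$ and $\mu'=\mu$. General sections of $\LL$ define a finite flat morphism $\rho: \Sym^n B \to \PP^n$ of degree $r$. A section $w$ of $\LL^m=\rho^*\OO(m)$ lifts $\rho$ to the total space of $\OO(m)$. The image is the zero set of the characteristic polynomial $A$ of $w$. The $(n+2)$-tuples of distinct points in a fiber of $\rho$ form a variety of dimension at most $n$, and it takes $n+1$ linear conditions for $w$ to be constant on one of them. So, for general $w$, no fiber of the lift has $n+2$ points.
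\end{proof}

\subsection{The degeneration}

\begin{theorem} \label{Tkey}
Suppose $d \geq rt$, and write $d=qt+rm$ with $0 \leq q<r$ and $m \geq 1$. Then every curve $C \subset X$ satisfies
\[h_C(m) \leq \gamma f_C.\]
\end{theorem}

\begin{proof}
Over an algebraically closed extension of $k$, choose forms $H \in S_m$ and $P_i \in S_{d-im}$, for $1 \leq i \leq r$, whose coefficients are algebraically independent over $k$. Put $P_0=F-\sum_{i \geq 1}P_iH^i$ and
\[P(x,w)=\sum_{i=0}^r P_i(x)w^i.\]
Then $F=P(x,H)$, and the coefficients of $P$ and $H$ together are algebraically independent over $\FF$. Let $K$ be the algebraic closure of the field generated over $\FF$ by the coefficients of $P$. Let $K'$ be the smallest algebraically closed field of definition of $C$ containing $K$, and let $s=\tau(C/K)$. We show that $h_C(m) \leq s \leq \gamma f_C$.

\medskip

{\bf The curve moves:}
The homogeneous coordinate ring of $C$ is a domain in which $P_r \neq 0$. So $P$, as a polynomial in $w$, has finitely many roots in $S_m/I_C(m)$. These roots form a finite set defined over $K'$, so each is rational over $K'$. The class of $H$ is one of them. Hence $K'(H)$ has transcendence degree at most $\dim I_C(m)$ over $K'$. Since $K(H)$ has transcendence degree $\dim S_m$ over $K$, it follows that $s \geq h_C(m)$.

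Let $\pi: {\bf P} \to \PP^n$ be the projective completion of the total space of $\OO(m)$, and view $P$ as the equation of a divisor of degree $r$ on the fibers of $\pi$. Setting $w=H$ gives a morphism $\tilde C \to \{P=0\} \subset {\bf P}$ which is defined over $K'$.

\medskip

{\bf Specialization:}
Let ${\mathcal P}=\prod_{i=0}^r S_{d-im}$, an affine space over $\FF$ with generic point $P$. It contains the $\FF$-point
\[P^*=Q(x)^qA(x,w).\]
Since $A$ is monic, the zero set of $P^*$ in ${\bf P}$ lies in $\pi^{-1}(T_1) \cup T_2$.

Let $z \in \PP^M$ be the Chow point of $C \subset \PP^n$, and let ${\mathcal Z}$ be the closure of $(P,z)$ in ${\mathcal P} \times \PP^M$ over $\FF$. The morphism ${\mathcal Z} \to {\mathcal P}$ is proper and dominant, with generic fiber of dimension $s$. So the fiber over $P^*$ contains a point $(P^*,z^*)$ of transcendence degree at least $s$ over $\FF$.

Choose a discrete valuation ring of the function field of ${\mathcal Z}$ centered at $(P^*,z^*)$. The algebraic closure of this function field is $K'$. By stable reduction for maps \cite{AO}, after a finite extension of the ring, the morphism $\tilde C \to {\bf P}$ extends to a semistable model of $\tilde C$. The special fiber of the model maps into $\{P^*=0\}$, and its pushforward to $\PP^n$ is the cycle with Chow point $z^*$.

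\medskip

{\bf The limit:}
Let $Y_i$ run through the components of the geometric special fiber whose images $C_i \subset \PP^n$ are curves. The point $z^*$ is determined by the $C_i$ and their multiplicities, so
\[s \leq \sum_i \tau(C_i/\FF).\]
For each $i$, either $C_i$ lies in $T_1$, or $Y_i$ maps onto a curve in $T_2$ whose projection is $C_i$. In both cases, Lemmas \ref{Lprojection} and \ref{Lprank}(1) give $\tau(C_i/\FF) \leq \gamma f_{Y_i}$. By Lemma \ref{Lprank}(2), $s \leq \gamma\sum_i f_{Y_i} \leq \gamma f_C$.
\end{proof}

\section{The $p$-rank and the degree} \label{Sdegree}

This section contains the proof of Theorem \ref{Tintro2}. Suppose $d \geq 20n$ and let $\delta=\lfloor d/(4n) \rfloor$, so that $\delta \geq d/(5n)$.

\subsection{Two facts about Hilbert functions}

Part (2) of the next lemma is a case of the interpolation results of Chardin and Philippon \cite{CP}. We include the short proof.

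\begin{lemma} \label{Lhilbert}
Let $K$ be an infinite field.
\begin{enumerate}
\item Let $Z \subset \PP^N_K$ be an integral closed subscheme. If $\dim Z \geq 2$, then $h_Z(i) \geq \binom{i+2}{2}$. If $Z$ has dimension $1$ and degree $\ell$, then
\[h_Z(i) \geq \sum_{j=0}^i \min(\ell,j+1) \geq \ell(i+1)-\binom{\ell}{2}.\]
\item Let $\Gamma \in \PP^N_K$ be a closed point of degree $e$ which is isolated in the zero set of $I_\Gamma(j)$. Then $h_\Gamma(i)=e$ for $i \geq Nj$.
\end{enumerate}
\end{lemma}

\begin{proof}
In part (1), the first claim holds since three general linear forms are algebraically independent on $Z$. For the second, $h_Z(j)-h_Z(j-1)$ is at least the value at $j$ of the Hilbert function of a hyperplane section. That function increases strictly until it reaches $\ell$.

In part (2), $\Gamma$ is still isolated in the zero scheme $W$ of $N$ general forms in $I_\Gamma(j)$. Let ${\mathcal K}$ be their Koszul complex twisted by $\OO(i)$, in degrees $-N, \ldots, 0$. Its terms have no higher cohomology, so $S_i$ surjects onto ${\mathbb H}^0({\mathcal K})$. The cohomology sheaves of ${\mathcal K}$ are supported on $W$, so in the derived category ${\mathcal K}$ splits according to the connected components of $W$. The summand at $\Gamma$ contributes $\OO_{W,\Gamma}$ to ${\mathbb H}^0({\mathcal K})$. So $S_i$ surjects onto the residue field of $\Gamma$.
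\end{proof}

\subsection{The generic hyperplane section}

Let $C \subset X$ be a curve of degree $e$. Choose coordinates such that $x_0$ and $x_1$ have no common zero on $C$. Over $K=k(\lambda)$, the hyperplane $x_1=\lambda x_0$ meets $C_K$ in the generic fiber of $C \to \PP^1$. This is a closed point $\Gamma \in \PP^{n-1}_K$ of degree $e$. As in Castelnuovo's method,
\begin{equation} \label{Ecast}
h_C(j) \geq \sum_{i=0}^j h_\Gamma(i) \geq (j+1)e-\sigma, \qquad \text{where } \sigma=\sum_{i \geq 0}(e-h_\Gamma(i)).
\end{equation}
Taking $j$ large shows that the arithmetic genus of $C$ is at most $\sigma-e+1$. Taking $j=d$ and using Lemma \ref{Lcount} and Corollary \ref{Cproj}(2) shows that $f_C \geq (d-n)e-\sigma-n+3$. Thus
\begin{equation} \label{Esqueeze}
(d-2n)e-\sigma \leq f_C \leq \sigma.
\end{equation}

\begin{proposition} \label{Pbase}
Let $Z \subset \PP^{n-1}_K$ be an irreducible component of the zero set of $I_\Gamma(\delta)$ which contains $\Gamma$, with its reduced structure.
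\begin{enumerate}
\item Then $\dim Z \geq 1$ and $h_\Gamma(i)=h_Z(i)$ for $i \leq \delta$. In particular, $e>\delta$.
\item If $Z$ has dimension $1$ and degree $\ell \leq \delta$, then $Z$ does not lie in $X_K$, and $e \leq \ell d$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $Z=\Gamma$, then Lemma \ref{Lhilbert}(2) gives $\sigma \leq (n-1)\delta e \leq de/4$. By \eqref{Esqueeze}, $d-2n \leq d/2$, which is false. So $\dim Z \geq 1$. A form of degree at most $\delta$ vanishes on $\Gamma$ if and only if it vanishes on $Z$, which gives the equality of Hilbert functions. Hence $e \geq h_Z(\delta) \geq \delta+1$.

By part (1), applied over $\bar K$, there is no curve of degree at most $\delta$ on $X_{\bar K}$. So, in part (2), $Z \cap X_K$ is a finite scheme of degree $\ell d$. It contains $\Gamma$.
\end{proof}

\subsection{Curves of arbitrary degree}

Let $c_1=1/(48\gamma r^3)$, with $\gamma$ and $r$ as in Section \ref{Sdegen}.

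\begin{theorem} \label{Tlower}
If $d \geq 1/c_1$, then every curve $C \subset X$ of degree $e$ satisfies $f_C \geq c_1\min(de,d^3)$.
\end{theorem}

\begin{proof}
Since $d \geq 2rt$, the integer $m$ in Theorem \ref{Tkey} satisfies $d/(2r) \leq m \leq d/r \leq \delta$. By Proposition \ref{Pbase}, either $\dim Z \geq 2$, or $Z$ has dimension $1$ and degree at least $\min(\delta+1,e/d)$. Let $u=\min(1,e/d^2)$. In both cases, Lemma \ref{Lhilbert}(1) shows for $i \leq m$ that
\[h_\Gamma(i)=h_Z(i) \geq \sum_{j=0}^i \min(e/d,\,j+1) \geq u\binom{i+2}{2}.\]
By Theorem \ref{Tkey} and \eqref{Ecast},
\[\gamma f_C \geq h_C(m) \geq u\binom{m+3}{3} \geq \frac{ud^3}{48r^3}. \qedhere\]
\end{proof}

\subsection{Curves of low degree}

\begin{theorem} \label{Tasymp}
Suppose $d \geq 20n$ and $C \subset X$ is a curve of degree $e \leq d^2/(50n^2)$.
\begin{enumerate}
\item Then $|f_C-de/2| \leq 35n^3e^2/d$.
\item There is an integer $1 \leq \ell \leq 8ne/d$ such that $\ell d-9n^2\ell^2 \leq e \leq \ell d$ and such that $C$ lies in a plane if $\ell=1$.
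\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z$ be as in Proposition \ref{Pbase}. Then $h_Z(\delta) \leq e \leq \delta^2/2$. By Lemma \ref{Lhilbert}(1), $Z$ has dimension $1$ and degree $\ell \leq \delta$, and $e \geq \ell(\delta+1)/2$. Thus $\ell \leq 8ne/d$. By Proposition \ref{Pbase}(2), $e \leq \ell d$ and $Z$ does not lie in $X_K$. Since this holds for every choice of $Z$, the point $\Gamma$ is isolated in the zero set of $I_\Gamma(d)$. So $h_\Gamma(i)=e$ for $i \geq (n-1)d$.

Fix one $Z$. If $\ell i<e$, then a form of degree $i$ vanishing on $\Gamma$ vanishes on $Z$, by B\'ezout's theorem. Since $h_\Gamma$ is non-decreasing, Lemma \ref{Lhilbert}(1) gives
\[h_\Gamma(i) \geq \min(e,\ell(i+1))-\binom{\ell}{2} \quad \text{for all } i \geq 0.\]
Summing over $i<(n-1)d$ yields
\begin{equation} \label{Esigma}
\sigma \leq \frac{e^2}{2\ell}+\frac{nd\ell^2}{2} \leq \frac{de}{2}+\frac{32n^3e^2}{d}.
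\end{equation}
Also $2ne \leq 3n^3e^2/d$, because $e \geq \delta+1>d/(4n)$. Part (1) now follows from \eqref{Esqueeze}.

By \eqref{Esqueeze} and the first inequality in \eqref{Esigma},
\[d-2n \leq \frac{2\sigma}{e} \leq \frac{e}{\ell}+8n^2\ell,\]
so $e \geq \ell d-9n^2\ell^2$. If $\ell=1$, then $\Gamma$ lies on a line. The ideal sheaf of the integral curve $C$ has vanishing $H^1$, so the $n-2$ linear equations of this line lift to linear equations of $C$.
\end{proof}

\section{The least $p$-rank} \label{Sleast}

In this section, we find the $p$-ranks of the plane sections of $X$ and complete the proof of Theorem \ref{Tintro1}.

\subsection{Plane sections}

\begin{proposition} \label{Pplane}
Suppose $d \geq 20n$. Then every plane $\Lambda$ meets $X$ in an integral curve, whose $p$-rank is $g_d-\nu$ for some $0 \leq \nu \leq 3(n-2)$. For each such $\nu$, the set $U_\nu$ of planes giving $p$-rank $g_d-\nu$ is constructible and non-empty, of dimension $3(n-2)-\nu$.
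\end{proposition}

\begin{proof}
{\bf The bound:}
By Proposition \ref{Pbase}(1), $X$ contains no line and hence no plane. Let $C$ be a component of $X \cap \Lambda$, of degree $e \leq d$. Then $h_C(d)=de-e(e-3)/2$. Lemma \ref{Lcount} and Corollary \ref{Cproj}(1) give
\begin{equation} \label{Eplane}
f_C \geq e(d-e)+\binom{e-1}{2}-3(n-2)+\tau(C/L_F).
\end{equation}
Since $f_C \leq \binom{e-1}{2}$, we get $e(d-e) \leq 3(n-2)<d-1$. Thus $e=d$, and $f_C=g_d-\nu$ with
\[0 \leq \tau(C/L_F) \leq 3(n-2)-\nu.\]
After stratifying the Grassmannian and making finite base changes, the plane sections have simultaneous normalizations of constant $p$-rank. So $U_\nu$ is constructible and defined over $L_F$. Applying the last inequality at its generic points gives $\dim U_\nu \leq 3(n-2)-\nu$.

\medskip

{\bf Singular sections:}
For $0 \leq \nu \leq 3(n-2)$, let $W_\nu$ be the variety of tuples $(F',\Lambda,y_1, \ldots, y_\nu)$, where $F' \in S_d$ and the $y_i \in \Lambda$ are distinct points at which $F'|_\Lambda$ vanishes to order at least $2$. These $3\nu$ conditions on $F'$ are independent, so $W_\nu$ is irreducible of dimension $\dim S_d+3(n-2)-\nu$. We claim that $W_\nu \to S_d$ is dominant. It suffices to take $\nu=3(n-2)$ and find an isolated point in one fiber.

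Let $\Lambda=\{x_3=\cdots=x_n=0\}$, and choose the $y_i$ to form $n-2$ non-collinear triples indexed by $3 \leq j \leq n$. Since $d \geq 3\nu$, there is a form $F_0(x_0,x_1,x_2)$ of degree $d$ with an ordinary node at each $y_i$. Choose $G_j(x_0,x_1,x_2)$ of degree $d-1$ which is non-zero at the points of the $j$th triple and zero at the other $y_i$. Let $F'=F_0+\sum_j x_jG_j$.

A tangent vector to the fiber over $F'$ moves $\Lambda$ to $x_j=\epsilon\lambda_j(x_0,x_1,x_2)$, with $\lambda_j$ linear, and satisfies $\sum_j \lambda_j(y_i)G_j(y_i)=0$ for all $i$. So $\lambda_j$ vanishes on the $j$th triple and is zero. The Hessian at an ordinary node is invertible in every characteristic, so the $y_i$ do not move either. This proves the claim.

\medskip

{\bf Non-empty:}
After enlarging $k$, choose a generic point of $W_\nu$ above $F$ and let $C=X \cap \Lambda$. The curve $C$ determines $\Lambda$ and has finitely many singular points, so $\tau(C/L_F)=3(n-2)-\nu$. By \eqref{Eplane}, $f_C \geq g_d-\nu$. On the other hand, $\tilde C$ has genus at most $g_d-\nu$. So $\Lambda$ is a point of $U_\nu$ of transcendence degree $3(n-2)-\nu$ over $L_F$.
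\end{proof}

\subsection{All other curves}

Let $c_2=300n^4/c_1^2$.

\begin{theorem} \label{Tleast}
Suppose $d \geq 2c_2$. If a curve $C \subset X$ is not a plane section, then $f_C \geq d^2-c_2d>g_d$. The least $p$-rank of a curve on $X$ is $g_d-3(n-2)$.
\end{theorem}

\begin{proof}
We may suppose $f_C \leq d^2$. Since $c_1d>1$, Theorem \ref{Tlower} gives $e \leq d/c_1 \leq d^2/(50n^2)$. Let $\ell \leq 8n/c_1$ be the integer from Theorem \ref{Tasymp}(2). By Proposition \ref{Pplane}, $C$ does not lie in a plane, so $\ell \geq 2$ and $e \geq 2d-576n^4/c_1^2$. By Theorem \ref{Tasymp}(1),
\[f_C \geq \frac{de}{2}-\frac{35n^3d}{c_1^2} \geq d^2-\frac{288n^4+35n^3}{c_1^2}\,d \geq d^2-c_2d.\]
This is at least $d^2/2>g_d$. The last claim then follows from Proposition \ref{Pplane}.
\end{proof}

\section{Previous work and open questions} \label{Sopen}

\subsection{Comparison with previous work}

Over ${\mathbb C}$, the genus bounds of Clemens, Ein and Xu \cite{Cl, Ein, Xu} come from the positivity of normal bundles, and they hold for much smaller $d$ than Theorem \ref{Tintro1}. Gaps in the set of genera on a very general surface were studied by Ciliberto, Flamini and Zaidenberg \cite{CFZ}. Curves of low degree on general complex hypersurfaces and complete intersections were studied by Chen and Yang \cite{CY} and by Chen, Church and Zhao \cite{CCZ}.

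In characteristic $p$, the closest results are the theorem of Riedl and Woolf on rational curves \cite{RW} and Smith's lower bound for the covering gonality \cite{Sm}. These also hold for much smaller $d$. Neither statement excludes curves of $p$-rank $0$ with large genus and gonality. We know of no earlier lower bound for the $p$-ranks of all curves on a generic hypersurface.

Several of the methods have precedents. With the genus in place of the $p$-rank, Corollary \ref{Cproj}(1) is Zariski's bound \cite{Za}, which Tyomkin extended to positive characteristic \cite{Ty}. The use of $2$-forms to limit the motion of cycles goes back to Mumford \cite{Mu}. Bounding a generic $p$-rank by degenerating to a singular curve is a standard technique \cite{Kob, FvdG}. The idea of specializing a hypersurface to a generic projection of another variety is due to Koll\'ar \cite{Kol}, who used it to study the degrees of curves.

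\subsection{A question about curves of large degree}

Intersecting $X$ with a general surface of degree $\ell \leq d$ in a general $\PP^3$ gives a curve of degree $e=\ell d$ and genus at most $de$. So Theorem \ref{Tlower} has the right order of magnitude for $e \leq d^2$. Beyond that range the bound stops growing. The method cannot give unbounded growth, since $h_C(m) \leq \dim S_m$ in Theorem \ref{Tkey}.

\begin{question}
For $X$ generic of large degree, is there an $\epsilon>0$ such that $f_C \geq \epsilon\deg(C)$ for every curve $C \subset X$?
\end{question}

\subsection{A question about hypersurfaces of small degree}

The size of $c_2$ comes from the auxiliary varieties in Section \ref{Sdegen}. We do not know how far the hypothesis on $d$ in Theorem \ref{Tintro1} can be relaxed.

\begin{question}
Is the least $p$-rank of a curve on a generic surface of degree $d$ in $\PP^3$ equal to $g_d-3$ for every $d \geq 5$?
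\end{question}

\begin{thebibliography}{99}

\bibitem{AO} D. Abramovich and F. Oort, {\it Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001), 89--100.

\bibitem{CP} M. Chardin and P. Philippon, {\it R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999), 471--481.

\bibitem{CCZ} N. Chen, B. Church and J. Zhao, {\it Curves on complete intersections and measures of irrationality}, arXiv:2406.12101.

\bibitem{CY} N. Chen and D. Yang, {\it Subvarieties of low degree on general hypersurfaces}, arXiv:2510.11865.

\bibitem{CFZ} C. Ciliberto, F. Flamini and M. Zaidenberg, {\it Genera of curves on a very general surface in $\PP^3$}, arXiv:1409.2758.

\bibitem{Cl} H. Clemens, {\it Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 629--636.

\bibitem{Ein} L. Ein, {\it Subvarieties of generic complete intersections}, Invent. Math. 94 (1988), 163--169.

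\bibitem{FvdG} C. Faber and G. van der Geer, {\it Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

\bibitem{Ha} R. Hartshorne, {\it Residues and duality}, Lecture Notes in Math. 20, Springer, 1966.

\bibitem{Ka} N. Katz, {\it Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{Kob} N. Koblitz, {\it $p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975), 119--218.

\bibitem{Kol} J. Koll\'ar, {\it Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem{Mu} D. Mumford, {\it Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.

\bibitem{RW} E. Riedl and M. Woolf, {\it Rational curves on complete intersections in positive characteristic}, arXiv:1609.05958.

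\bibitem{SK} T. Shioda and T. Katsura, {\it On Fermat varieties}, T\^ohoku Math. J. 31 (1979), 97--115.

\bibitem{Sm} G. Smith, {\it Covering gonalities of complete intersections in positive characteristic}, arXiv:2005.08878.

\bibitem{Ty} I. Tyomkin, {\it On Zariski's theorem in positive characteristic}, J. Eur. Math. Soc. 15 (2013), 1783--1803.

\bibitem{Xu} G. Xu, {\it Subvarieties of general hypersurfaces in projective space}, J. Differential Geom. 39 (1994), 139--172.

\bibitem{Za} O. Zariski, {\it Dimension-theoretic characterization of maximal irreducible algebraic systems of plane nodal curves of a given order $n$ and with a given number $d$ of nodes}, Amer. J. Math. 104 (1982), 209--226.

\end{thebibliography}

\end{document}
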